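\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\def\OO{{\mathcal O}}
\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\XX{{\mathbb X}}
\def\Qbar{\overline{\mathbb Q}}
\def\cX{{\mathcal X}}
\def\cY{{\mathcal Y}}
\def\cP{{\mathcal P}}
\def\cI{{\mathcal I}}
\DeclareMathOperator{\Ddim}{Ddim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\KS}{KS}
\DeclareMathOperator{\id}{id}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{propositionalpha}[theoremalpha]{Proposition}
\newtheorem{corollaryalpha}[theoremalpha]{Corollary}
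\theoremstyle{definition}
\newtheorem*{introremark}{Remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Diagonal dimension and fields of definition]{The diagonal dimension of abelian varieties, Kodaira--Spencer classes, and fields of definition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The diagonal dimension of a smooth projective variety of dimension $n$ counts the cones needed to build the structure sheaf of the diagonal from external products. It lies between $n$ and $2n$, and Olander showed that curves of positive genus attain the upper bound. We prove that the upper bound is sharp in every dimension. It is attained by very general polarized abelian varieties, K3 surfaces and hypersurfaces of degree at least $n+2$. This follows from a lower bound in terms of the Kodaira--Spencer classes of derivations of the ground field. The field of definition does matter: an abelian $n$-fold defined over a number field has diagonal dimension at most $\lceil 3n/2\rceil$, and a complex curve $C$ is defined over a number field if and only if $C\times C$ has diagonal dimension less than $4$.
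\end{abstract}

\maketitle

Beilinson's description of the derived category of $\PP^n$ (\cite{beilinson}) comes from a resolution of the diagonal, of length $n$, by external products of vector bundles. An arbitrary smooth projective variety $X$ has no such resolution, but a substitute exists if one allows cones and direct summands. The \emph{diagonal dimension} $\Ddim X$, introduced by Ballard and Favero in \cite{bf}, is the least $d$ for which there are objects $F,G$ of the bounded derived category $D(X)$ such that $\OO_\Delta$ is obtained from $F\boxtimes G$ by sums, shifts, summands and at most $d$ cones. It bounds the Rouquier dimension of $D(X)$ from above, and by the arguments of Rouquier (\cite[\S 7]{rouquier}, see also \cite[Lemma 2.16]{bf})
\begin{equation}\label{eq:bounds}
\dim X\le \Ddim X\le 2\dim X .
\end{equation}

The first inequality is an equality for projective spaces and, more generally, for smooth projective toric varieties (\cite{hhl}). Much less is known about the second one, since a lower bound for $\Ddim X$ has to take all pairs $F,G$ into account. Elagin and Lunts conjectured that curves of positive genus have diagonal dimension $2$ (\cite[Conjecture 4.16]{el}), and this was proved by Olander (\cite{olander}). To our knowledge it has remained open whether the value $2\dim X$ occurs in any dimension greater than one, and the diagonal dimension of a very general abelian variety or K3 surface has not been determined. In this paper we settle both questions.

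\begin{introremark}
One cannot simply take products of Olander's examples, because the objects $F$ and $G$ on a product of curves need not be external products themselves. We will see that $\Ddim(C\times C)=4$ holds for some elliptic curves $C$ and fails for others.
\end{introremark}

\subsection{Derivations of the ground field.}
We work over $\CC$. A derivation $\partial:\CC\to\CC$ can be applied to the coefficients of the equations of $X$. This produces a first order deformation of $X$, and hence a class
\[
\kappa_X(\partial)\in H^1(X,T_X)
\]
(see Subsection \ref{subs:KS}). These classes vanish if $X$ is defined over $\Qbar$. At the other extreme, if $X$ is a very general member of a family, they include all the Kodaira--Spencer classes of the family. They are familiar from the study of algebraic cycles by means of spreads (see e.g. \cite{gg}).

What is special about such a deformation is that every object of $D(X)$, and every morphism, deforms along with $X$. Now deform only the second factor of $X\times X$. Every external product survives, together with all its endomorphisms, whereas the diagonal is obstructed. We will show that each such obstruction costs two cones.

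\subsection{Statement of the results.}
The main result is the following.

\begin{theoremalpha}\label{thm:general}
Let $X$ be one of the following complex varieties of dimension $n$:
\begin{enumerate}
\item a very general polarized abelian variety, of any given type;
\item a very general polarized K3 surface or, more generally, a very general member of a locally complete family of polarized irreducible holomorphic symplectic manifolds with $b_2\ge 4$;
\item a very general hypersurface of degree $d\ge n+2$ in $\PP^{n+1}$;
\item a product of $n$ smooth projective curves, none of which is defined over $\Qbar$.
\end{enumerate}
Then
\[
\Ddim X=2n .
\]
The same holds for every smooth projective $n$-fold with a surjective morphism onto $X$.
\end{theoremalpha}

This is deduced in \S\ref{sect:general} from a bound valid for all varieties, which is proved in \S\ref{sect:ghost} and \S\ref{sect:product}.

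\begin{theoremalpha}\label{thm:KS}
Let $X$ be a smooth projective complex variety and let $\partial_1,\dots,\partial_\ell$ be derivations of $\CC$, not necessarily distinct. If
\[
\kappa_X(\partial_1)\wedge\dots\wedge\kappa_X(\partial_\ell)\ne 0\quad\text{in }H^\ell(X,\textstyle\bigwedge^\ell T_X),
\]
then $\Ddim X\ge 2\ell$.
\end{theoremalpha}

When the canonical bundle is trivial and $\ell=\dim X$, the product in the statement is the Yukawa coupling. In \S\ref{sect:arith} we show that Theorem \ref{thm:general} is false without a transcendence assumption.

\begin{propositionalpha}\label{prop:arith}
Let $X$ be a complex variety of dimension $n$.
\begin{enumerate}
\item If $X$ is an abelian variety defined over $\Qbar$, or a product of smooth projective curves defined over $\Qbar$, then $\Ddim X\le\lceil 3n/2\rceil$.
\item If $X$ is the Fermat hypersurface of degree $d\ge n+2$, then $\Ddim X\le n+2$.
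\end{enumerate}
\end{propositionalpha}

The proof combines Belyi's theorem with a reduction to tensor products of Dynkin quivers. That reduction is not new. Ballard, Favero and Katzarkov used it to bound Rouquier dimensions of varieties of Fermat type (\cite{bfk}), and Elagin studied the dimensions of such tensor products (\cite{elagin}). Comparing the upper and lower bounds we obtain:

\begin{corollaryalpha}\label{cor:final}
Let $n\ge 2$.
\begin{enumerate}
\item A smooth projective complex curve $C$ is defined over $\Qbar$ if and only if $\Ddim C^n<2n$.
\item In the moduli space of principally polarized abelian $n$-folds, the loci $\{\Ddim=2n\}$ and $\{\Ddim<2n\}$ are both dense in the classical topology.
\end{enumerate}
\end{corollaryalpha}

In particular the upper semicontinuity of the diagonal dimension, expected in \cite[\S4]{el}, fails for families of abelian surfaces. The final section collects some questions that remain open.

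\section{Notation and preliminaries}\label{sect:prelim}

Varieties are irreducible and defined over $\CC$. Functors between derived categories are derived. For a smooth projective variety $X$ we write $\Omega=\Omega^1_X$, we denote by $\Delta:X\to X\times X$ the diagonal and by $p_1,p_2$ the projections, and we set $F\boxtimes G=p_1^*F\otimes p_2^*G$.

\subsection{Generation and ghost maps.}\label{subs:ghost}
Let $P$ be an object of a triangulated category. The subcategory $\langle P\rangle_1$ consists of the direct summands of finite sums of shifts of $P$. The subcategory $\langle P\rangle_{m+1}$ consists of the direct summands of cones of morphisms from an object of $\langle P\rangle_1$ to an object of $\langle P\rangle_m$. Thus
\[
\Ddim X=\min\{d\>|\>\OO_\Delta\in\langle F\boxtimes G\rangle_{d+1}\text{ for some }F,G\in D(X)\}.
\]
For any object $K$ we put
\[
H_P(K)=\bigoplus_{i\in\mathbb Z}\Hom(P,K[i]).
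\]
This is a graded right module over the graded ring $\End^*(P)=H_P(P)$. A morphism $f$ is \emph{$P$-ghost} if $H_P(f)=0$. We will use the ghost lemma (\cite[Lemma 4.11]{rouquier}): \emph{if $K\in\langle P\rangle_m$, then every composition $K\to K_1\to\dots\to K_m$ of $m$ $P$-ghost morphisms is zero.}

\subsection{Kodaira--Spencer classes of derivations.}\label{subs:KS}
Let $\partial$ be a derivation of $\CC$ and let $R=\CC[[t]]$. The map
\[
\varphi:\CC\to R,\qquad \varphi(c)=\sum_{m\ge 0}\frac{t^m}{m!}\,\partial^m c,
\]
is a ring homomorphism which reduces to the identity modulo $t$. Therefore
\begin{equation}\label{eq:deformation}
\cX:=X\otimes_{\CC,\varphi}R
\end{equation}
is smooth and projective over $R$, with special fibre $X$. We regard $R$-schemes as $\CC$-schemes through the usual inclusion $\CC\subset R$. The projection $\cX\to X$ is then a morphism of schemes, restricting to the identity on the special fibre, but it is not a morphism of $\CC$-schemes unless $\partial=0$.

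Let $\cX_1=\cX\otimes_R R/(t^2)$. We define $\kappa_X(\partial)\in\Ext^1(\Omega,\OO_X)=H^1(X,T_X)$ to be the Kodaira--Spencer class of $\cX_1$, that is, the class of
\begin{equation}\label{eq:KS-ext}
0\to\OO_X\xrightarrow{\,dt\,}\Omega^1_{\cX_1/\CC}|_X\to\Omega\to 0 .
\end{equation}

Suppose that $X$ is the fibre of a smooth projective family over a variety $S_0$, defined over a subfield $k_0\subset\CC$, at a point $s\in S_0(\CC)$. If $\partial$ vanishes on $k_0$, then $h\mapsto\partial(h(s))$ is a tangent vector at $s$, which we call $\partial s$. The scheme $\cX_1$ is the pullback of the family along the morphism $\Spec\CC[t]/(t^2)\to S_0$ given by $h\mapsto h(s)+t\,\partial(h(s))$. Hence
\begin{equation}\label{eq:KS-family}
\kappa_X(\partial)=\KS_s(\partial s),
\end{equation}
where $\KS_s$ is the ordinary Kodaira--Spencer map. Every $X$ is a fibre of a family defined over $\Qbar$, and every derivation vanishes on $\Qbar$. So (\ref{eq:KS-family}) also shows that $\kappa_X$ is a $\CC$-linear function of $\partial$.

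\subsection{Retracts.}\label{subs:retract}
This subsection and the next are needed only for the last assertion of Theorem \ref{thm:general} and for Proposition \ref{prop:arith}.

The diagonal dimension of a smooth proper dg algebra $A$ is defined as above, using the diagonal bimodule and bimodules $F\otimes_\CC G$ with $F$ and $G$ perfect (\cite[\S4]{el}). It is a Morita invariant, and it equals $\Ddim X$ when $A$ is the dg endomorphism algebra of a generator of $D(X)$. In the same way it is defined for the quotient stack of a smooth projective variety by a finite group.

Let $A$ and $B$ be smooth and proper. Let $M$ be a perfect $A$--$B$-bimodule and $N$ a perfect $B$--$A$-bimodule, and assume that $A$ is a direct summand of $M\otimes_BN$. Then $\Ddim A\le\Ddim B$. Indeed, the exact functor $K\mapsto M\otimes_BK\otimes_BN$ takes external products to external products, and takes $B$ to $M\otimes_BN$. We will use three cases of this.

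\noindent\emph{(a) If $f:Y\to X$ is a surjective morphism of smooth projective varieties of the same dimension, then $\Ddim X\le\Ddim Y$.} The kernel of $f_*f^*$ is $\Delta_*f_*\OO_Y$. It has $\OO_\Delta$ as a summand, because the composition $\OO_X\to f_*\OO_Y\to f_*\omega_{Y/X}\to\OO_X$ is multiplication by $\deg f$.

\noindent\emph{(b) If a finite group $H$ acts on $Y$, then $\Ddim Y\le\Ddim\,[Y/H]$.} For the quotient map $\pi$, the kernel of $\pi^*\pi_*$ is the direct sum of the structure sheaves of the graphs of the elements of $H$.

\noindent\emph{(c) Let $\Lambda$ and $B$ be finite dimensional algebras of finite global dimension. If there is $T\in D^b(B)$ such that $\End^*(T)$ is $\Lambda$, concentrated in degree zero, then $\Ddim\Lambda\le\Ddim B$.} Here one takes $M=T$ and $N=\RHom_B(T,B)$.

Finally, the path algebra of a quiver without oriented cycles has a projective bimodule resolution of length at most one. So a tensor product of $r$ such algebras has diagonal dimension at most $r$.

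\subsection{Orbifold projective spaces.}\label{subs:GL}
Let $m_1,\dots,m_{n+2}\ge 2$ be integers. Let $\XX(m_1,\dots,m_{n+2})$ be the root stack of $\PP^n$ along $n+2$ hyperplanes in general position, with these orders. We denote by $\CC A_r$ the path algebra of the linearly oriented quiver with $r$ vertices. We need the following facts, all of which can be found in \cite{himo} (for $n=1$ see also \cite{gl}, \cite{klm}).

\noindent\emph{(a)} The stack $\XX(m_1,\dots,m_{n+2})$ has a tilting bundle, whose endomorphism algebra has finite global dimension.

\noindent\emph{(b)} If $\sum 1/m_i\le 1$, then there is a fully faithful exact functor
\[
D^b(\mathrm{coh}\,\XX(m_1,\dots,m_{n+2}))\longrightarrow D^b(\CC A_{m_1-1}\otimes\dots\otimes\CC A_{m_{n+2}-1}).
\]
This is Orlov's embedding (\cite{orlov}) into the maximally graded singularity category of $\sum x_i^{m_i}$, followed by the description of that category due to Futaki and Ueda (\cite{fu}).

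\section{Obstruction classes and ghost maps}\label{sect:ghost}

\subsection{Compositions of two ghost maps.}
We begin with a formal criterion. It is an instance of the description of the Adams filtration by powers of the ghost ideal (see \cite{christensen}). We include the proof.

\begin{lemma}\label{lem:split}
Let $P$ be an object of a $\CC$-linear triangulated category, and let
\[
L\xrightarrow{\,e\,}M\xrightarrow{\,c\,}K\xrightarrow{\,o\,}L[1]
\]
be an exact triangle with $H_P(K)$ finite dimensional. Assume that $H_P(c)$ has a section $s$ which is a homomorphism of graded $\End^*(P)$-modules. Then $o$ is a composition of two $P$-ghost morphisms.
\end{lemma}

\begin{proof}
Choose a homogeneous basis $u_a:P[-i_a]\to K$ of $H_P(K)$ and put $Q=\bigoplus_aP[-i_a]$. Let $u:Q\to K$ and $v:Q\to M$ be the morphisms with components $u_a$ and $s(u_a)$. Then $cv=u$. Moreover
\[
H_P(v)=s\circ H_P(u),
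\]
because the two sides are $\End^*(P)$-linear and agree on the standard basis of the free module $H_P(Q)$.

Complete $u$ to an exact triangle $N\xrightarrow{w}Q\xrightarrow{u}K\xrightarrow{b}N[1]$. Since $H_P(u)$ is surjective, $b$ is $P$-ghost. The pair $(v,\id_K)$ extends to a morphism of triangles, so there is $h:N\to L$ with
\[
eh=vw,\qquad h[1]\circ b=o .
\]
We have $H_P(e)H_P(h)=s\,H_P(u)H_P(w)=0$. As $H_P(c)$ is surjective in all degrees, $H_P(e)$ is injective. Hence $h$ is $P$-ghost too.
\end{proof}

\subsection{The obstruction class of the diagonal.}
Let $X$ be a smooth projective variety, let $\partial$ be a derivation of $\CC$, and let $\cX$ be as in (\ref{eq:deformation}). Writing $X_R$ for the trivial deformation, we set
\[
Y=X\times X,\qquad \cY=X_R\times_R\cX=X\times_\CC\cX .
\]
Let $j:Y\to\cY$ be the inclusion of the special fibre. Let $I\subset\OO_Y$ and $\cI\subset\OO_\cY$ be the ideals of the diagonal of $Y$, so that $t\in\cI$.

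Neither $\cI$ nor $\OO_\cY$ has $t$-torsion. Therefore the derived pullback $j^*j_*\OO_\Delta$ is represented by the complex
\begin{equation}\label{eq:two-term}
\cI/t\cI\longrightarrow\OO_Y
\end{equation}
in degrees $-1$ and $0$. Its cokernel is $\OO_\Delta$ and its kernel is $t\OO_\cY/t\cI\cong\OO_\Delta$. So the counit $c$ of the adjunction fits into an exact triangle
\begin{equation}\label{eq:triangle}
\OO_\Delta[1]\longrightarrow j^*j_*\OO_\Delta\xrightarrow{\ c\ }\OO_\Delta\xrightarrow{\,o(\partial)\,}\OO_\Delta[2].
\end{equation}
The next statement is the heart of the paper. Note that $o(\partial)$ does not depend on $F$ and $G$.

\begin{proposition}\label{prop:double-ghost}
For all $F,G\in D(X)$, the morphism $o(\partial)$ is a composition of two $(F\boxtimes G)$-ghost morphisms.
\end{proposition}

\begin{proof}
Put $P=F\boxtimes G$. Consider the morphisms of schemes $q_1:\cY\to X_R\to X$ and $q_2:\cY\to\cX\to X$. They satisfy $q_ij=p_i$. Hence
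\[
\cP:=q_1^*F\otimes q_2^*G
\]
is a perfect complex on $\cY$ with $j^*\cP=P$.

We claim that the ring homomorphism
\begin{equation}\label{eq:restriction}
j^*:\End^*(\cP)\longrightarrow\End^*(P)
\end{equation}
is surjective. By flat base change and the K\"unneth formula over $R$,
\[
\RHom(\cP,\cP)\cong\bigl(\RHom(F,F)\otimes_\CC R\bigr)\otimes_R\bigl(\RHom(G,G)\otimes_{\CC,\varphi}R\bigr).
\]
A complex of vector spaces is isomorphic in the derived category to the sum of its shifted cohomology spaces. So each factor is a finite sum of shifts of $R$, and $\End^*(\cP)$ is a free $R$-module. In particular $t$ acts injectively on it. The long exact sequence of the triangle $\cP\xrightarrow{t}\cP\to j_*P$ then shows that $\End^*(\cP)$ surjects onto $H_\cP(j_*P)=\End^*(P)$. This proves the claim.

For $u:P\to\OO_\Delta[i]$, let $u^\flat:\cP\to j_*\OO_\Delta[i]$ be the adjoint morphism, and define
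\[
s(u)=j^*(u^\flat):P\longrightarrow j^*j_*\OO_\Delta[i].
\]
The map $s$ is additive, and $c\circ s(u)=u$ by adjunction. Let $\lambda\in\End^*(P)$ be homogeneous. By the surjectivity of (\ref{eq:restriction}) we can write $\lambda=j^*\tilde\lambda$. Naturality of the adjunction gives $(u\lambda)^\flat=u^\flat\tilde\lambda$, and so $s(u\lambda)=s(u)\lambda$. Thus $s$ is an $\End^*(P)$-linear section of $H_P(c)$, and Lemma \ref{lem:split} applies to (\ref{eq:triangle}).
\end{proof}

\section{Products of obstruction classes}\label{sect:product}

\subsection{Relation with the Kodaira--Spencer class.}
Let $a:\OO_\Delta\to\Delta_*\Omega[1]$ be the universal Atiyah class, that is, the class of
\begin{equation}\label{eq:atiyah}
0\to I/I^2\to\OO_Y/I^2\to\OO_\Delta\to 0 .
\end{equation}
Obstruction classes are in general products of an Atiyah class and a Kodaira--Spencer class (\cite{km}, \cite{ht}). The case we need can be checked directly.

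\begin{lemma}\label{lem:product}
We have $o(\partial)=\pm\,\Delta_*(\kappa_X(\partial))[1]\circ a$.
\end{lemma}

\begin{proof}
By (\ref{eq:two-term}), $o(\partial)$ is up to sign the Yoneda class of
\begin{equation}\label{eq:yoneda1}
0\to\OO_\Delta\xrightarrow{\,t\,}\cI/t\cI\to\OO_Y\to\OO_\Delta\to 0 .
\end{equation}
Near the diagonal, $\cI$ is generated by a regular sequence $t,z_1,\dots,z_n$. So the conormal sequence
\begin{equation}\label{eq:conormal}
0\to\OO_\Delta\xrightarrow{\,t\,}\cI/\cI^2\to I/I^2\to 0
\end{equation}
is exact. Since $t\cI\subset\cI^2$, the sequence (\ref{eq:yoneda1}) maps to the splice
\[
0\to\OO_\Delta\xrightarrow{\,t\,}\cI/\cI^2\to\OO_Y/I^2\to\OO_\Delta\to 0
\]
of (\ref{eq:conormal}) and (\ref{eq:atiyah}), by the identity at both ends. Hence the two extensions have the same class.

It remains to identify (\ref{eq:conormal}). As $t^2\in\cI^2$, the sheaf $\cI/\cI^2$ is the conormal sheaf of the diagonal in $X\times\cX_1$. There the diagonal is the graph of the inclusion $X\to\cX_1$, so its conormal sheaf is $\Omega^1_{\cX_1/\CC}|_X$. Under this identification (\ref{eq:conormal}) becomes (\ref{eq:KS-ext}).
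\end{proof}

\subsection{Nonvanishing.}
The following is a consequence of the Hochschild--Kostant--Rosenberg isomorphism, in the form given in \cite{caldararu}. We recall the argument. Shifts of morphisms are omitted from the notation.

\begin{lemma}\label{lem:nonzero}
Let $\kappa_i=\kappa_X(\partial_i)$ for $i=1,\dots,\ell$. If $\kappa_1\wedge\dots\wedge\kappa_\ell\ne0$, then
\[
o(\partial_\ell)\circ\dots\circ o(\partial_1):\OO_\Delta\longrightarrow\OO_\Delta[2\ell]
\]
is not zero.
\end{lemma}

\begin{proof}
Write $\Delta_*\Omega=p_2^*\Omega\otimes\OO_\Delta$, so that $\Delta_*\kappa_i=p_2^*\kappa_i\otimes\id$. Iterating $a$ we get morphisms
\[
a^r:\OO_\Delta\longrightarrow p_2^*\Omega^{\otimes r}\otimes\OO_\Delta[r]=\Delta_*\Omega^{\otimes r}[r].
\]
Morphisms acting on different factors of a tensor product commute up to sign. So by Lemma \ref{lem:product} the composition in the statement is $\pm\Delta_*(\kappa_1\otimes\dots\otimes\kappa_\ell)\circ a^\ell$. Let $\alpha_r:\Delta^*\OO_\Delta\to\Omega^{\otimes r}[r]$ be adjoint to $a^r$. We have to show that
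\begin{equation}\label{eq:adjoint}
(\kappa_1\otimes\dots\otimes\kappa_\ell)\circ\alpha_\ell\ne0 .
\end{equation}

Let $x_1,\dots,x_n$ be local coordinates on $X$. Near the corresponding point of the diagonal, $\OO_\Delta$ is resolved by the Koszul complex on the functions $p_2^*x_i-p_1^*x_i$. Let $\iota_i$ be the contraction dual to the $i$-th generator of this complex. Then $a$ is represented by the chain map $\pm\sum_i dx_i\otimes\iota_i$. The $\iota_i$ anticommute, and the Koszul differential vanishes on the diagonal. It follows that $\mathcal H^{-r}(\alpha_r)$ maps $\mathcal H^{-r}(\Delta^*\OO_\Delta)$ isomorphically onto the subbundle $\Omega^r\subset\Omega^{\otimes r}$ of alternating tensors.

In characteristic zero this subbundle is a direct summand. Composing the $\alpha_r$ with the projections onto these summands gives an isomorphism $\Delta^*\OO_\Delta\cong\bigoplus_r\Omega^r[r]$. Let $\sigma:\Omega^\ell[\ell]\to\Delta^*\OO_\Delta$ be the inclusion of the $\ell$-th summand. Then $\alpha_\ell\circ\sigma$ is a morphism between two sheaves placed in the same degree, so it is determined by its effect on $\mathcal H^{-\ell}$. It is therefore the inclusion $\Omega^\ell\subset\Omega^{\otimes\ell}$, which is dual to the projection $T_X^{\otimes\ell}\to\bigwedge^\ell T_X$. Hence the composition of (\ref{eq:adjoint}) with $\sigma$ is a nonzero multiple of $\kappa_1\wedge\dots\wedge\kappa_\ell\in\Ext^\ell(\Omega^\ell,\OO_X)$.
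\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:KS}]
Let $F,G\in D(X)$. By Proposition \ref{prop:double-ghost}, the morphism $o(\partial_\ell)\circ\dots\circ o(\partial_1)$ is a composition of $2\ell$ morphisms which are $(F\boxtimes G)$-ghost. By Lemma \ref{lem:nonzero} it is not zero. The ghost lemma gives $\OO_\Delta\notin\langle F\boxtimes G\rangle_{2\ell}$. Since $F$ and $G$ are arbitrary, $\Ddim X\ge2\ell$.
\end{proof}

\section{Very general varieties}\label{sect:general}

\subsection{Families.}
Theorem \ref{thm:KS} has the following consequence, in which derivations no longer appear.

\begin{corollary}\label{cor:family}
Let $\{X_s\}_{s\in S}$ be a smooth projective family over a complex variety $S$, and let $s\in S$ be very general. If there are $v_1,\dots,v_\ell\in T_sS$ such that
\[
\KS_s(v_1)\wedge\dots\wedge\KS_s(v_\ell)\ne0,
\]
then $\Ddim X_s\ge2\ell$.
\end{corollary}

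\begin{proof}
The family descends to a family over a variety $S_0$ defined over a countable algebraically closed subfield $k_0\subset\CC$. Outside a countable union of proper closed subsets of $S$, the morphism $s:\Spec\CC\to S_0$ has the generic point as its image, and so it embeds $k_0(S_0)$ in $\CC$. A tangent vector $v$ at such a point is a $k_0$-derivation $k_0(S_0)\to\CC$. Since the characteristic is zero, it extends to a derivation $\partial$ of $\CC$. Then $v=\partial s$, and $\KS_s(v)=\kappa_{X_s}(\partial)$ by (\ref{eq:KS-family}). Now apply Theorem \ref{thm:KS}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:general}.}
By (\ref{eq:bounds}) it is enough to prove that $\Ddim X\ge 2n$. The last assertion of the Theorem then follows from Subsection \ref{subs:retract}(a). In the first three cases we apply Corollary \ref{cor:family} with $\ell=n$.

\smallskip
\noindent\emph{(1) Abelian varieties.} Let $V$ be the tangent space of $X$ at the origin and let $W=H^1(X,\OO_X)$. Then $H^1(X,T_X)=V\otimes W$ and $H^n(X,\bigwedge^nT_X)=\bigwedge^nV\otimes\bigwedge^nW$. The $n$-th power of $\kappa\in V\otimes W$ is $\pm n!\det\kappa$. The polarization identifies $W$ with $V$, and the image of the Kodaira--Spencer map of the universal polarized family (with level structure) is the space of symmetric tensors. This space contains tensors with nonzero determinant.

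\smallskip
\noindent\emph{(2) Symplectic manifolds.} The symplectic form gives an isomorphism $T_X\cong\Omega$, and hence an isomorphism of algebras
\[
\textstyle\bigoplus_rH^r(X,\bigwedge^rT_X)\cong\bigoplus_rH^{r,r}(X).
\]
The image of the Kodaira--Spencer map corresponds to the orthogonal complement of the polarization in $H^{1,1}(X)$, with respect to the Beauville--Bogomolov form $q$ (see \cite[\S1]{huybrechts}). This complement has dimension $b_2-3>0$, and $q$ is nondegenerate on it. So it contains a class $\gamma$ with $q(\gamma)\ne0$. By the Fujiki relation, $\int_X\gamma^n$ is a positive multiple of $q(\gamma)^{n/2}$. Thus $\gamma^n\ne0$.

\smallskip
\noindent\emph{(3) Hypersurfaces.} Let $J$ be the Jacobian ring of the equation of $X$. By Griffiths' theory (see \cite[Chapter 6]{voisin}), the primitive part of $H^{n-r,r}(X)$ is isomorphic to $J_{(r+1)d-n-2}$. Moreover, contraction with the Kodaira--Spencer class of a form of degree $d$ corresponds to multiplication by that form, up to a nonzero constant. Since $d\ge n+2$ and $J$ is generated in degree one, the multiplication
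\[
J_{d-n-2}\otimes J_d^{\otimes n}\longrightarrow J_{(n+1)d-n-2}\cong H^n(X,\OO_X)
\]
is surjective, and its target is not zero. So there are Kodaira--Spencer classes $\kappa_1,\dots,\kappa_n$ such that contraction with $\kappa_1\wedge\dots\wedge\kappa_n$ is a nonzero map $H^0(X,\omega_X)\to H^n(X,\OO_X)$.

\smallskip
\noindent\emph{(4) Products of curves.} Let $X=C_1\times\dots\times C_n$. Each $C_i$ has positive genus. It is therefore the fibre at a point $s_i$ of the universal curve over a fine moduli space of curves with level structure, defined over $\Qbar$ (in genus one we also mark a point). The Kodaira--Spencer map of this family is injective. By hypothesis $s_i$ is not a $\Qbar$-point, so some local function defined over $\Qbar$ takes a transcendental value at $s_i$. There is a derivation of $\CC$ which does not vanish on this value. By (\ref{eq:KS-family}), the linear map $\kappa_{C_i}$ is not zero.

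A complex vector space is not a finite union of proper subspaces. So there is a single derivation $\partial$ with $\kappa_{C_i}(\partial)\ne0$ for all $i$. The class $\kappa_X(\partial)$ is the sum of the pullbacks of the $\kappa_{C_i}(\partial)$. These commute with each other and have square zero. Therefore
\[
\kappa_X(\partial)^n=n!\ \kappa_{C_1}(\partial)\boxtimes\dots\boxtimes\kappa_{C_n}(\partial),
\]
which is not zero by the K\"unneth formula. We conclude by Theorem \ref{thm:KS}. \qed

\section{Varieties defined over number fields}\label{sect:arith}

\subsection{Triangle orbifolds.}
We will use Belyi's theorem in the following well-known form.

\begin{lemma}\label{lem:belyi}
Let $C$ be a smooth projective curve defined over $\Qbar$. There are a finite cover $C'\to C$, with $C'$ smooth, and a finite group $H$ acting on $C'$, such that $[C'/H]\cong\XX(2,3,m)$ for some $m\ge6$.
\end{lemma}

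\begin{proof}
Passing to a cover, we may assume that $C$ has positive genus. By \cite{belyi} there is a finite map $C\to\PP^1$ unramified outside $\{0,1,\infty\}$. Compose it with the quotient $\PP^1\to\PP^1/S_3=\PP^1$ by the group permuting these three points. This quotient has three branch points. One is the image of $\{0,1,\infty\}$, and over the other two all ramification indices are equal to $2$ and to $3$ respectively. The composition, and hence also its Galois closure $C'\to\PP^1$, has the same indices over these two points and no further branch points.

Let $H$ be the Galois group, and let $m$ be the ramification index of $C'$ over the remaining branch point. Then $[C'/H]=\XX(2,3,m)$. Since $C'$ has positive genus, the Riemann--Hurwitz formula gives $\frac12+\frac13+\frac1m\le1$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:arith}.}
(1) An abelian $n$-fold $X$ over $\Qbar$ is generated by a curve $C$ through the origin, defined over $\Qbar$, and the sum map $C^n\to X$ is surjective. Replacing $C$ by its normalization and using Subsection \ref{subs:retract}(a), we may assume that $X=C_1\times\dots\times C_n$.

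Apply Lemma \ref{lem:belyi} to each factor, and let $\XX_i=\XX(2,3,m_i)$ be the resulting orbifolds. Let $\Lambda_i$ be the endomorphism algebra of a tilting bundle on $\XX_i$. The external product of these bundles is a tilting bundle on $\prod\XX_i$. By Subsection \ref{subs:retract}(a),(b),
\[
\Ddim X\le\Ddim\,(\XX_1\times\dots\times\XX_n)=\Ddim\,(\Lambda_1\otimes\dots\otimes\Lambda_n).
\]
Since $\CC A_1=\CC$, Subsection \ref{subs:GL}(b) provides an object $T_i\in D^b(\CC A_2\otimes\CC A_{m_i-1})$ with $\End^*(T_i)=\Lambda_i$, namely the image of the tilting bundle. Applying Subsection \ref{subs:retract}(c) to $T_1\otimes\dots\otimes T_n$ we get
\[
\Ddim X\le\Ddim\bigl((\CC A_2)^{\otimes n}\otimes\CC A_{m_1-1}\otimes\dots\otimes\CC A_{m_n-1}\bigr).
\]
The algebra $\CC A_2\otimes\CC A_2$ of the commutative square is derived equivalent to the path algebra of a quiver of type $D_4$ (see e.g. \cite{klm}). Grouping the factors $\CC A_2$ in pairs, we see that the algebra on the right is derived equivalent to a tensor product of $\lceil n/2\rceil+n$ path algebras of Dynkin quivers. Its diagonal dimension is therefore at most $\lceil 3n/2\rceil$.

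\smallskip
(2) The quotient stack of the Fermat hypersurface by the diagonal group $\mu_d^{n+2}/\mu_d$ is $\XX(d,\dots,d)$. Since $(n+2)/d\le1$, the same argument gives
\[
\Ddim X\le\Ddim\,(\CC A_{d-1})^{\otimes(n+2)}\le n+2 . \qquad\qed
\]

\subsection{Proof of Corollary \ref{cor:final}.}
For $n\ge2$ we have $\lceil 3n/2\rceil<2n$. So (1) follows from Theorem \ref{thm:general}(4) and Proposition \ref{prop:arith}(1). The very general points and the $\Qbar$-points of the moduli space are both dense in the classical topology. So (2) follows from Theorem \ref{thm:general}(1) and Proposition \ref{prop:arith}(1). \qed

\section{Remarks and open questions}

\subsection{Fano hypersurfaces.}
Theorem \ref{thm:KS} also gives information when $\ell<\dim X$. Let $X\subset\PP^{n+1}$ be a very general hypersurface of any degree $d\ge3$. Put $r=\lfloor(n+1)/d\rfloor$ and $\ell=n-2r$, and assume that $\ell>0$. In the notation of \S\ref{sect:general}, the multiplication
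\[
J_{(r+1)d-n-2}\otimes J_d^{\otimes\ell}\longrightarrow J_{(n-r+1)d-n-2}
\]
is surjective. Its target is not zero, since the two indices are nonnegative and add up to the socle degree $(n+2)(d-2)$. Hence
\[
\Ddim X\ge 2n-4\left\lfloor\frac{n+1}{d}\right\rfloor .
\]
For $d=n+1$ this gives Fano $n$-folds of diagonal dimension at least $2n-4$.

\subsection{Rouquier dimension.}
Our lower bound says nothing about the Rouquier dimension of $D(X)$. The kernel morphism $o(\partial)$ induces a morphism $E\to E[2]$ for each $E\in D(X)$. This is always zero, as one sees by applying Proposition \ref{prop:double-ghost} to $E^\vee\boxtimes E$. What Theorem \ref{thm:general} does show is that, for the varieties listed there, the bound $2\dim X$ for the Rouquier dimension cannot be improved just by finding a shorter construction of the diagonal from external products.

\subsection{The exact value over number fields.}
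We have not determined the diagonal dimension of the varieties in Proposition \ref{prop:arith}. All classes $\kappa_X(\partial)$ vanish for them, and we know no variety over $\Qbar$ with $\Ddim X>\dim X+1$. It would be interesting to decide whether one exists. Mixed cases are open as well. The simplest is a product of two elliptic curves, exactly one of which has transcendental $j$-invariant.

\end{document}
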